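# Vertex deletion to every minor-closed class in time $2^{O(k)}n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every proper minor-closed graph class we give a deterministic algorithm that decides, in time $2^{O(k)}n$, whether deleting at most $k$ vertices puts an $n$-vertex graph in the class. The best previous general bounds were $2^{O(k^{16})}n^2$ and $f(k)\,n^{1+o(1)}$. The result also improves the $2^{O(k\log k)}n$ algorithm for Vertex Planarization. For $k=0$ it gives linear-time testing for any fixed minor.

## 1. Introduction

Fix a finite nonempty family $\mathcal F$ of nonempty graphs. In **$\mathcal F$-Deletion** we are given an $n$-vertex graph $G$ and an integer $k$. We must find a set $S$ of at most $k$ vertices such that $G-S$ has no minor in $\mathcal F$, or report that none exists. By the Graph Minor Theorem, this covers vertex deletion to every proper minor-closed class.

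The best previous bounds that I know of are the following.

| Target class | Running time | Source |
|---|---|---|
| any | $2^{k^{O_{\mathcal F}(1)}}n^2$ | Morelle, Sau, Stamoulis, Thilikos [MSST] |
| any | $2^{O(k^{16})}n^2$ | Gorsky, Seweryn, Wiederrecht [GSW] |
| any | $f(k)\,n^{1+o(1)}$, by testing obstructions | Korhonen, Pilipczuk, Stamoulis [KPS] |
| bounded genus | $2^{O(k^2\log k)}n$ | Kociumaka, Pilipczuk [KP] |
| planar | $2^{O(k\log k)}n$ | Jansen, Lokshtanov, Saurabh [JLS] |
| $\mathcal F$ contains a planar graph | $2^{O(k)}n^2$; randomized $2^{O(k)}n$ if all members are connected | Kim et al. [K+]; Fomin et al. [FLMS] |

**Theorem 1.** For every $\mathcal F$, a deterministic algorithm solves $\mathcal F$-Deletion in time $2^{O(k)}n$.

**Corollary 2.** For every fixed graph $H$, one can decide in time $O(n)$ whether $H$ is a minor of an $n$-vertex graph. Hence every proper minor-closed class can be recognized in time $O(n)$.

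To my knowledge, the dependence $2^{O(k)}$ is new even for Vertex Planarization, and the linear dependence on $n$ is new even for $k=0$. We work on a word RAM with adjacency lists. The constants depend on $\mathcal F$ and are very large, and the algorithm contains a finite table depending on $\mathcal F$.

The proof has three main steps.

1. **Treewidth reduction (Section 4).** In polynomial time we reduce the compression version of the problem to polynomially many instances of treewidth $O(k)$. We combine Baker's shifting [B] with an edge-deletion rule that preserves a prescribed forest. For planarization, a reduction to treewidth $O(k)$ appears in [JLS].
2. **Signatures (Section 5).** Baste, Sau and Thilikos [BST] bound the number of behaviours of a graph with $t$ boundary vertices by $2^{O(t\log t)}$. We show that deleting at most $k$ vertices from *one fixed graph* produces only $2^{O(t+k)}$ relevant behaviours. The proof names vertices along bounded-degree spanning trees; related structures are used to impose orders in [EKK].
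3. **Linear time (Section 7).** We cut the graph into pieces of size $2^{O(k)}$ by the method of Levi and Ron [LR], and shrink the pieces using the first two steps.

## 2. Preliminaries

Let $q$ be the largest order of a graph in $\mathcal F$, and put $h=2q$. A graph with no minor in $\mathcal F$ is $K_q$-minor-free. Hidden constants depend on $\mathcal F$ and on parameters declared fixed, and $O(k)$ means $O(k+1)$.

We identify components with their vertex sets. We write $N(U)$ for the set of neighbours of $U$ outside $U$, and $N[U]=U\cup N(U)$. The graph $G\langle U\rangle$ has vertex set $N[U]$ and all edges with an end in $U$. A **group** of $G-Y$ is the union of all components of $G-Y$ that have one given neighbourhood in $G$.

**Equivalence.** For $B\subseteq V(G_1)\cap V(G_2)$, write $G_1\equiv_B G_2$ if the following holds. For every graph $K$ whose vertices outside $B$ are new, and every $S\subseteq B$, the graphs $(G_1\cup K)-S$ and $(G_2\cup K)-S$ have the same minors on at most $h$ vertices.

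This equivalence relation is preserved by shrinking $B$ and by deleting vertices of $B$. It is also preserved by gluing the same graph to both sides along $B$, and the new vertices may then be added to $B$.

For an ordered set $B$ of constant size, the **type** of $(G,B)$ lists, for each $S\subseteq B$, the minors of $G-S$ rooted at $B\setminus S$ that have at most $h$ further vertices. There are $O(1)$ types, they are computable in polynomial time [RS95], and equal types imply equivalence.

**Rooted grids.** Let $\operatorname{bd}(G,Q)$ be the largest $r$ such that $G$ has a model of the $r\times r$ grid in which every branch set meets $Q$. This is the bidimensionality of Thilikos and Wiederrecht. Splitting a grid into square blocks gives
$$
\begin{aligned}
\operatorname{bd}(G,Q\cup Q')&<(\operatorname{bd}(G,Q)+1)(\operatorname{bd}(G,Q')+1),\\
\operatorname{bd}(G,Q)&<(|X|+1)(\operatorname{bd}(G-X,Q)+1).
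\end{aligned}\tag{1}
$$

We use the following known results for fixed $p$.

- **(R1)** A $K_p$-minor-free graph on $x$ vertices has $O(x)$ edges, and there are $2^{O(x)}$ such graphs up to isomorphism [BBK]. A canonical numbering of an $x$-vertex graph is computable in time $2^{O(x)}$ [BL].
- **(R2)** In a $K_p$-minor-free graph of treewidth $w$, one can find in polynomial time a tree decomposition of width $O(w)$ and a grid model of side $\Omega(w)$ [DH, DHK].

The next two lemmas are standard; see [K+].

**Lemma 2.1.** For every $p$ there is an integer $a\ge1$ with the following property. Let $J$ be $K_p$-minor-free, let $W\subseteq V(J)$, and let $\mathcal U$ be a family of disjoint connected sets in $J-W$. The sets $N(U)\cap W$, $U\in\mathcal U$, take at most $a(|W|+1)$ values. Those of size greater than $a$, counted with multiplicity, have total size at most $a|W|$.

*Proof.* Suppose $K_p$-minor-free graphs have at most $d$ edges per vertex, and take $a\ge2d$. Contracting the members with more than $a$ neighbours in $W$ and counting edges gives the second assertion.

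For the first, start with the edgeless graph on $W$ and scan $\mathcal U$. If $N(U)\cap W$ contains a nonadjacent pair, use $U$ to join that pair. The resulting graph is a minor of $J$, so this happens at most $d|W|$ times. The other sets $N(U)\cap W$ are cliques in a $2d$-degenerate graph, which has $O(|W|+1)$ cliques. ∎

From now on, $a$ is the constant for $p=h$.

**Lemma 2.2.** Suppose we are given a tree decomposition of $J-Y_0$ of width $w$. Suppose $J-Y_0$ has at most $\nu$ disjoint connected sets with more than $b$ neighbours in $Y_0$ each. In polynomial time we can find $Y\supseteq Y_0$ with $|Y|\le|Y_0|+2\nu(w+1)$ such that every component of $J-Y$ has at most $b+2(w+1)$ neighbours.

*Proof.* Process the rooted decomposition bottom-up. Mark a node if the vertices in the bags of its subtree, minus the bags already marked, contain a connected set with more than $b$ neighbours in $Y_0$. Such a set meets the current bag, since it was not found earlier, and it avoids the earlier marked bags. Hence the sets found are disjoint, and at most $\nu$ nodes are marked.

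Close the marked nodes under least common ancestors and add their bags to $Y_0$. Each remaining component has at most $b$ neighbours in $Y_0$, and its other neighbours lie in two bags. ∎

If $J$ excludes a fixed minor, Lemma 2.1 lets us take $b=O(1)$ and $\nu\le|Y_0|$. In that case $J-Y$ has $O(|Y|+1)$ groups.

## 3. Deleting edges while keeping a forest

Flat walls appear only in Lemma 3.1. We use the terminology of [MSST, Section 5] and the following results.

- **(F1)** Given a $K_p$-minor-free graph $J$ and a wall of height $f(p)r$, one can find in polynomial time a set $A$ with $|A|\le f(p)$ and a flatness pair of $J-A$ of height $r$. Here $f$ depends only on $p$ [KTW, SST].
- **(F2)** Given a flatness pair, one can compute in polynomial time a tilt at any subwall. Its compass lies in the influence of that subwall. One can also compute a regular pair of the same height whose compass is contained in the given compass. Tilts of regular pairs are regular [SST].
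- **(F3)** For fixed $|A|,\ell,r$, every sufficiently high flatness pair of $J-A$ has a tilt of height $r$, at some subwall, that is $\ell$-homogeneous with respect to every subset of $A$ [SST, MSST]. Finding it requires only the folios of the augmented flaps, which are computable in polynomial time [RS95].
- **(F4)** For every bound on $|A|$ there are $\ell,r$ with the following property. Suppose a regular flatness pair of $J-A$ has height $r$ and is $\ell$-homogeneous with respect to $A$. Then deleting the compass of a tilt at its central $7$-subwall does not change the minors of $J$ on at most $h$ vertices. This is the irrelevant-vertex theorem of [BST, Section 5].

**Lemma 3.1.** Fix $p$. Given a $K_p$-minor-free graph $J$ and $r\ge1$, one can find in polynomial time one of the following:

- a tree decomposition of width $O(r)$;
- an $r\times r$ grid model and, for each branch set $U$, a cycle in $J[U]$ all of whose edges $e$ satisfy $J-e\equiv_{V(J)\setminus U}J$.

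*Proof.* By (R2) and (F1), we obtain either the decomposition or a flatness pair of $J-A$ whose height is a large constant times $r$.

Cut the wall into an $r\times r$ array of connected tiles of large constant height. In each tile, take a subwall several bricks away from the border and compute its tilt. The compasses of these tilts are connected. Each lies in the influence of its subwall, so they are pairwise disjoint and each meets only its own tile. Adding each compass to its tile gives the grid model.

Inside each compass, (F2) and (F3) give a pair as in (F4) that is homogeneous with respect to all subsets of $A$. Choose an internal brick of its central $7$-subwall as the cycle.

Let $K,S$ be as in the definition of $\equiv_{V(J)\setminus U}$. Neither touches the compass. So the pair remains a regular homogeneous flatness pair in $(J\cup K)-S$, with apex set $A\setminus S$. Any edges that $K$ adds within $A$ change all augmented flaps alike and preserve homogeneity. Now apply (F4). ∎

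The next lemma adapts the treewidth-modulator argument of [BST]. Its new features are the protected forest $F$ and the boundary set $Q$, which may be arbitrarily large.

**Lemma 3.2.** Fix $p,b$. Let $J$ be $K_p$-minor-free, let $F\subseteq J$ be a forest, and let $T,Q\subseteq V(J)$ satisfy $\operatorname{bd}(J-T,Q)\le b$. In polynomial time one can find a spanning subgraph $J'$ of $J$ containing $F$, and a set $Y\supseteq T$, such that:

1. $J'\equiv_{T\cup Q}J$, and no deleted edge has an end in $T\cup Q$;
2. $|Y|=O(|T|)$;
3. every component of $J'-Y$ has treewidth $O(1)$ and has $O(1)$ neighbours.

*Proof.* We recursively process pairs $(U,D)$ with $D\subseteq U$. The set $D$ contains $T\cap U$ and every vertex of $U$ with a neighbour outside $U$. Start with $(V(J),T)$.

Put $y=|D|$ and apply Lemma 3.1 to $J[U]$ with $r=(b+1)\lceil\sqrt{y+1}\rceil$.

Suppose it returns a grid. Some $(b+1)\times(b+1)$ block avoids $D$. This block lies in $J-T$, so one of its branch sets also avoids $Q$. The cycle in that branch set has an edge $e\notin F$. Since the branch set avoids $D\cup Q$, we have $J-e\equiv_{T\cup Q}J$. Delete $e$ and restart the whole procedure.

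Otherwise we have a decomposition of width $O(\sqrt{y+1})$. Stop if $y$ is below a suitable constant. If it is not, take a separation $(U_1,U_2)$ of $J[U]$ of order $O(\sqrt y)$ with at most $2y/3$ vertices of $D$ strictly on either side. Recurse on $(U_i,D_i)$, where $D_i=(D\cap U_i)\cup(U_1\cap U_2)$. We have
$$|D_i|\le 3y/4,\qquad |D_1|+|D_2|\le y\bigl(1+O(y^{-1/2})\bigr).$$

Eventually a run finishes without deleting an edge. Let $Y_0$ be the union of the sets $D$ at its leaves. The sizes $y$ decrease geometrically along each branch, so the product of the factors $1+O(y^{-1/2})$ along a branch is bounded. Thus $|Y_0|=O(|T|)$.

Each component outside $Y_0$ lies within one leaf set $U$ and so has bounded treewidth. Apply Lemma 2.2. ∎

**Corollary 3.3.** Given a $K_h$-minor-free graph $J$ and $T\subseteq V(J)$, one can compute in polynomial time a graph $J^*\equiv_TJ$ with $O(|T|+1)$ vertices.

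*Proof.* Apply Lemma 3.2 with $Q$ and $F$ empty. For each of the $O(|T|+1)$ groups $U$ of $J'-Y$, replace $J'\langle U\rangle$ by a smallest graph of the same type, taken from a fixed finite table. ∎

## 4. Reduction to treewidth $O(k)$

A **terminal instance** is a triple $(G,T,k)$ such that $G-T$ is $K_h$-minor-free. A set $S\subseteq V(G)\setminus T$ is **admissible** if $|S|\le k$ and $G-S$ is $K_h$-minor-free.

**Theorem 4.1.** Fix $\gamma>0$. Given a terminal instance, one can compute in polynomial time a list of $O((k+1)n^\gamma)$ triples $(Z,G',Y)$ such that:

1. $Z\cap T=\emptyset$, and $G'$ is a spanning subgraph of $G$ with $G'\equiv_{V(G)\setminus Z}G$;
2. $T\subseteq Y$, $|Y|=O(|T|)$, and $\operatorname{tw}(G'-Y)=O(k)$;
3. every admissible set is disjoint from $Z$ for some triple in the list.

### 4.1 Layers

A graph is **$g$-almost embedded** if it is the union of a graph drawn in a surface of Euler genus at most $g$ and at most $g$ disjoint *vortices*. The vortices are assigned pairwise disjoint closed discs. Each disc meets the drawing exactly in the vertices $u_1,u_2,\dots$ that the drawing shares with the vortex, and these lie in this order on its boundary. The vortex has a path decomposition of width at most $g$ whose $i$th bag contains $u_i$.

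- **(R3)** There is $g=g(h)$ such that every $K_h$-minor-free graph has a tree decomposition of adhesion at most $g$ in which the torso at each node $t$ is $g$-almost embedded after deleting a set $A_t$ of at most $g$ vertices. All of this is computable in polynomial time [RS03, DHK, GKR].
- **(R4)** For fixed $g$, a connected minor of radius $r$ of a $g$-almost embedded graph has treewidth $O(r)$ [G].

We need one consequence of (R4).

> $(*)$ Let $\Gamma$ be a minor of a $g$-almost embedded graph. If every vertex of $Q$ is within distance $\ell\ge1$ of one of $O(1)$ centres, then $\operatorname{bd}(\Gamma,Q)=O(\ell)$.

Indeed, extend a $Q$-rooted $r\times r$ grid model to cover its component, and contract the branch sets. The result has treewidth at least $r-1$. It is connected and covered by $O(1)$ balls of radius $\ell$, so its radius is $O(\ell)$.

**Lemma 4.2.** Fix $g$. The vertices of a $g$-almost embedded graph $\Gamma$ can be partitioned in polynomial time into layers $L_0,L_1,\dots$ with the following properties, where $\Gamma_i=\Gamma-\bigcup_{j<i}L_j$.

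1. Every edge joins equal or consecutive layers.
2. For $i\ge1$ and each component $D$ of $\Gamma_i$, the graph $\Gamma[D\cap L_i]$ has $O(1)$ components.
3. $\operatorname{bd}(\Gamma_i,L_i\cup\dots\cup L_{i+\ell-1})=O(\ell)$.
4. $\operatorname{bd}(\Gamma-D,N(D))=O(1)$ for every connected set $D$.

*Proof.* By adding isolated vertices, assume that there is a vortex and that every disc has a vertex on its boundary. Let $L_0$ consist of all vortex vertices. For $i\ge1$, call a face of $\Gamma_i$ *outer* if it contains a disc, and let $L_i$ consist of the vertices on outer faces.

Deleting a vertex of $L_i$ exposes its remaining neighbours to an outer face. This proves property 1.

For property 2, the set $D\cap L_i$ is covered by the boundary walks of outer faces that lie in $D$. These walks have all their vertices in $L_i$. Each is also a boundary walk of a face of $D$ containing a disc. There are at most $g$ such faces. Since $D$ is connected, each has at most $g+1$ boundary walks.

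For property 3 with $i\ge1$, add a vertex in each face of $\Gamma_i$, adjacent to all vertices on that face. For $j\ge i$, a vertex $v\in L_{j+1}$ is incident with a face of $\Gamma_i$ contained in an outer face of $\Gamma_{j+1}$. The former face is incident with a vertex of $L_i\cup\dots\cup L_j$, since otherwise the two faces coincide and $v\in L_i$. So the first $\ell$ layers are within distance $2\ell$ of the vertices added to outer faces, and $(*)$ applies.

For $i=0$, do the same with the faces outside the discs. As centres, add to each vortex one vertex adjacent to the whole vortex. This increases its width by one.

For property 4, contract $D$ to a single centre and apply $(*)$. ∎

### 4.2 A hierarchy

A **hierarchy** of a graph $H$ is a rooted forest whose nodes are connected vertex sets. The roots are the components of $H$. Each node $C$ has a nonempty **top** $P(C)\subseteq C$, and its children are the components of $H[C]-P(C)$. There are at most $|V(H)|$ nodes. We write $C^-$ for the parent of $C$, with $P(C^-)=\emptyset$ for a root.

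Nodes will be classified as **narrow** or **wide**. Let $Q_\ell(C)$ be the union of the tops of $C$ and of all descendants reached from $C$ in fewer than $\ell$ steps, each step going to a wide child. Every component of $H[C]-Q_\ell(C)$ is then a descendant that is narrow or exactly $\ell$ generations below $C$.

**Lemma 4.3.** There is a constant $\kappa$ with the following property. For a $K_h$-minor-free graph $H$, one can compute in polynomial time a hierarchy with narrow roots and a forest $F\subseteq H$ such that:

- **(H1)** If $C$ is narrow, then $|N(C)|\le\kappa$. For every node, $|N(C)\setminus P(C^-)|\le\kappa$.
- **(H2)** $\operatorname{bd}(H-C,N(C))\le\kappa$.
- **(H3)** $\operatorname{bd}(H[C],Q_\ell(C))\le\kappa\ell$.
- **(H4)** Let $C_0,C_1,C_2,C_3$ be a descending path of wide nodes. There are at most $\kappa$ subtrees of $F[C_0\setminus C_3]$ and at most $\kappa$ further vertices that together meet every path from $C_3$ to $V(H)\setminus C_0$.

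*Proof.* Root the decomposition from (R3), and write $\beta(t)$ for its bags. Add to $A_t$ the adhesion set shared with the parent. Let $V_t$ be the union of the bags in the subtree at $t$. Call the components of $H[V_t]-\beta(t)$ the *branches* at $t$.

Define $\Gamma^t$ on $\beta(t)\setminus A_t$ by joining two vertices if they are adjacent in $H$ or have neighbours in a common branch. This is a subgraph of the almost embedded part of the torso. Layer it by Lemma 4.2, temporarily keeping the newly removed vertices as isolated vertices.

The *home* of a vertex is the highest $t$ whose bag contains it. Its *level* is $0$ if it belongs to $A_t$, and otherwise is its layer number in $\Gamma^t$. Its *rank* is the pair (depth of home, level), ordered lexicographically.

For each rank, take the components of the subgraph induced by the vertices of at least that rank. These sets are the nodes. Let $P(C)$ consist of the vertices of least rank in $C$. Since $C$ is connected, they have a common home $t$ and level $i$, which we also assign to $C$. Call $C$ narrow if $N(C)\subseteq A_t$, and wide otherwise.

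Nodes of level $0$ are narrow. A node of level $i\ge1$ consists of a component $D$ of $\Gamma^t_i$ and all branches adjacent to $D$. In this case
$$P(C)=D\cap L_i,\qquad N(C)\setminus A_t=N_{\Gamma^t}(D)\subseteq L_{i-1}.$$
So the parent of a wide node has the same home and level $i-1$, and its top contains $N(C)\setminus A_t$. This proves (H1).

Consider a minor model in $H-A_t$ all of whose branch sets meet $\beta(t)$. Intersecting them with $\beta(t)$ gives a model in $\Gamma^t$. Hence (H2) follows from Lemma 4.2(4) and (1). Also, $Q_\ell(C)\setminus A_t\subseteq L_i\cup\dots\cup L_{i+\ell-1}$, so (H3) follows from Lemma 4.2(3) and (1).

For each $t$, each even $i\ge2$, and each component $K$ of $\Gamma^t[L_i]$, let $\widehat K$ be $K$ together with its adjacent branches. This set is connected in $H$.

For fixed $t$, these sets are disjoint, because the neighbours of a branch outside $A_t$ form a clique in $\Gamma^t$. A set defined at a proper descendant of $t$ lies in one branch at $t$. Sets defined at incomparable decomposition nodes are disjoint. The family of all $\widehat K$ is therefore laminar. Working from small sets to large ones, construct a forest $F$ in which each $\widehat K$ induces a tree.

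For (H4), choose $j\in\{0,1\}$ such that $C_j$ has even level. Every path in question meets $N(C_{j+1})\subseteq P(C_j)\cup A_t$. By Lemma 4.2(2), the set $P(C_j)$ is covered by $O(1)$ sets $\widehat K$. These lie in $C_j\setminus C_{j+2}$. ∎

### 4.3 Proof of Theorem 4.1

Apply Lemma 4.3 to $H=G-T$. Neighbourhoods of nodes are taken in $H$. Let $c$ be a constant fixed in Step 3, and let $\mu>0$ be a small constant depending on $\gamma$. Choose an integer $\lambda=O(k)$ with
$$\lambda\ge4(k+1)(c+1),\qquad 2kc/\lambda\le\mu.$$

**Step 1: choosing $Z$.** For a shift $s\in\{0,\dots,\lambda-1\}$, call a node *selected* if its depth is $s$ modulo $\lambda$. For each selected $C$, choose a descendant $\phi(C)$ exactly $c$ generations below it. If there is none, put $\phi(C)=\emptyset$. Call $C\setminus\phi(C)$ the **ring** of $C$, and set
$$Z=\bigcup_{C\text{ selected}}\bigl((C\setminus\phi(C))\cup P(C^-)\bigr).$$
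We construct a short list of pairs $(s,\phi)$ such that every $S\subseteq V(H)$ of size at most $k$ avoids one of the resulting sets $Z$.

Fix $S$. Call a node *critical* if its top meets $S$ or two of its children meet $S$. There are at most $2k$ critical nodes. Hence at least $\lambda/2$ shifts are *clean*, meaning that no critical node has depth congruent to one of $s-1,\dots,s+c-1$.

For a clean shift, each selected $C$ meeting $S$ has a unique descendant $C'$, exactly $c$ generations below it, with $S\cap C\subseteq C'$. If $\phi(C)=C'$ for all these nodes, then $S\cap Z=\emptyset$.

Put $\theta_C=|C'|/|C|$. Along the chain of nodes containing any one vertex of $S$, the terms $\log(1/\theta_C)$ from all clean shifts sum to at most $c\log n$, by telescoping. So some clean shift satisfies
$$\prod_C\theta_C\ge n^{-2kc/\lambda}\ge n^{-\mu}.$$

Let $z=\lceil n^\mu\rceil$. Encode $\phi(C)$ by a label in $[z]$, independently of $S$, as follows. Each candidate $C''$ receives $\lfloor z|C''|/|C|\rfloor$ labels, and a largest candidate also receives all unused labels.

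The desired candidate $C'$ receives at least a $\theta_C^2$ fraction of the labels. This is clear if it is the chosen largest candidate. Otherwise $\theta_C\le1/2$ and $z\theta_C\ge1$, so its fraction is at least $\theta_C/2\ge\theta_C^2$. Thus the successful label vectors contain a product set of density at least $n^{-2\mu}$ in $[z]^n$.

Linial, Luby, Saks and Zuckerman [LLSZ] deterministically construct a subset of $[z]^n$ that meets every product set of density at least $\varepsilon$. Its size is polynomial in $z\log n/\varepsilon$, and the time is polynomial in $zn/\varepsilon$. For small $\mu$, this gives $O(n^\gamma)$ choices of $\phi$ per shift.

Discard the choices for which $G[Z\cup T]$ has a $K_h$ minor. A choice avoided by an admissible set is not discarded. This proves property 3.

**Step 2: constructing $G'$ and $Y$.** Since $\lambda>c$, any two rings are disjoint or nested. Process each component $M$ of each maximal ring $C\setminus\phi(C)$ in turn. Let $J$ be the current graph induced on $N_G[M]\setminus\phi(C)$, and put
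$$T_M=N_G(M)\cap T,\qquad Q=V(J)\cap\bigl(N(C)\cup N(\phi(C))\bigr).$$

By (H1), all but $\kappa$ vertices of $J$ lie in $Z\cup T$. So $J$ is $K_{h+\kappa}$-minor-free.

Moreover, $\operatorname{bd}(J-T_M,Q)=O(1)$. For $N(\phi(C))$ this follows from (H2). For $N(C)$, delete the at most $\kappa$ vertices of $N(C)\setminus P(C^-)$ and apply (H3) to $C^-$ with $\ell=1$. Then combine the bounds using (1).

Apply Lemma 3.2 to $J,T_M,Q$, protecting $F\cap J$, and call the resulting vertex set $Y_M$. Vertices of $J$ outside $T_M\cup Q$ lie in $M$ and have all their neighbours in $J$. The edge deletions therefore preserve $\equiv_{V(G)\setminus Z}$. Let $G'$ be the final graph. It contains $F$ and satisfies property 1.

Let $Y$ consist of $T$ and the sets $Y_M\cap M$ for which $|T_M|>a$. Lemma 2.1, applied in $G[Z\cup T]$, gives $|Y|=O(|T|)$. For every other $M$ we have $|Y_M|=O(1)$, so $G'[M]$ itself has bounded treewidth.

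Consequently there is a constant $\eta$, **independent of $c$**, such that:

> $(**)$ Every component of $G'[M]-Y$ has treewidth at most $\eta$ and has at most $\eta$ neighbours in $G'[M]$.

**Step 3: small cuts.** Put
$$e=2\eta+2,\qquad c=3e,\qquad \sigma=\kappa e+e\kappa^e,\qquad \Lambda=\lambda+2c.$$

*Claim.* If $C^*$ is $\Lambda$ generations above $C$, then some set of at most $\sigma$ vertices meets every path in $G'-Y$ from $C$ to $V(H)\setminus C^*$.

If a node on the path from $C^*$ to $C$ is narrow, take its neighbourhood. Otherwise that path contains wide nodes $C_0,\dots,C_{2c}$ with $C_0$ selected. The ring of $C_0$ contains $C_0\setminus C_c$ if $\phi(C_0)=C_c$, and contains $C_c\setminus C_{2c}$ otherwise. After renaming, assume that $C_0\setminus C_c$ lies in a maximal ring.

If the claim fails, Menger's theorem gives more than $\sigma$ disjoint paths in $G'-Y$ from $C_c$ to $V(H)\setminus C_0$, with interiors in $C_0\setminus C_c$.

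Apply (H4) to $C_{3j},\dots,C_{3j+3}$ for $0\le j<e$. Discard the at most $\kappa e$ paths that meet the further vertices supplied by (H4). By pigeonhole, $e$ of the remaining paths all meet the same $e$ trees, one for each $j$. These trees are disjoint. The trees and the interiors of these paths lie in one $G'[M]$.

Let $K$ be the component of $G'[M]-Y$ containing the first path's interior. It meets all $e$ trees and has at most $\eta$ neighbours in $G'[M]$. So it contains at least $e-\eta$ trees entirely, and hence contains all $e$ path interiors.

The unions of one such tree and one path interior form a bramble in $K$. A hitting set must meet all these trees or all these paths. Thus $K$ has treewidth at least $e-\eta-1>\eta$, contradicting $(**)$. This proves the claim.

**Step 4: bounding the treewidth.** Take a $w\times w$ grid model in $G'-Y$ with $w>\sigma$. Its rows and columns are connected sets.

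Let $C$ be a deepest node containing a whole row. Going upwards from $C$, including $C$ itself, let $C^*$ be the first node that is narrow or $\Lambda$ generations above $C$. By (H1) or the claim, at most $\sigma$ vertices separate $C$ from $V(H)\setminus C^*$ in $G'-Y$.

Some column avoids this separator, and it meets $C$. Hence every row avoiding the separator lies in $C^*$. There are at least $w'=(w-\sigma)/(\sigma+1)$ consecutive such rows. Divide them into $(\sigma+1)\times(\sigma+1)$ blocks.

We show that every block meets $Q_{2\Lambda+1}(C^*)$. Otherwise a block lies in a proper descendant $K$ of $C^*$ of one of two kinds.

- *$K$ is $2\Lambda+1$ generations below $C^*$.* Apply the claim to $K$. One of the $\sigma+1$ rows through the block avoids the separator, and so lies in the ancestor $\Lambda$ generations above $K$. That ancestor is deeper than $C$, a contradiction.
- *$K$ is narrow.* Some row and some column through the block avoid $N(K)$, and so lie in $K$. The column meets $C$. The choice of $C$ then gives $C\subseteq K\subsetneq C^*$, contradicting the choice of $C^*$.

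Contracting the blocks and applying (H3) gives $\lfloor w'/(\sigma+1)\rfloor\le\kappa(2\Lambda+1)$. So $w=O(k)$, and (R2) gives $\operatorname{tw}(G'-Y)=O(k)$. ∎

## 5. Single-exponentially many signatures

**Theorem 5.1.** Let $(G,T,k)$ be a terminal instance and put $m=|T|+k+1$. One can assign to each admissible set a *signature*, computable in time $2^{O(m)}n^{O(1)}$, such that only $2^{O(m)}$ signatures occur, and sets $S,S'$ with the same signature satisfy $G-S\equiv_TG-S'$.

Corollary 3.3 reduces $G-S$ to $O(m)$ vertices, and (R1) describes the unlabelled result with $O(m)$ bits. The difficulty is to name the terminals without spending $\log m$ bits on each. We do this with a protected forest.

*Proof.* Fix an admissible set $S$. All choices below are made deterministically.

**Step 1: finding bounded-degree trees.** We use two known polynomial-time algorithms.

- Given a connected graph and $d\ge3$, one can find either a spanning tree of maximum degree at most $d$, or a nonempty set $A$ whose deletion leaves at least $(d-2)|A|$ components. This is the algorithm of Fürer and Raghavachari [FR] with its witness set.
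- Suppose a bipartite graph has sides $A\ne\emptyset$ and $B$, with $|B|\ge\Delta|A|$ and no isolated vertex in $B$. One can find a nonempty $A'\subseteq A$ and assign to each of its vertices $\Delta$ neighbours, all distinct, such that the assigned vertices have no neighbours outside $A'$. This is the Expansion Lemma [C+].

Put $\Delta=(3a^2(2a+3))^2$ and $d=2a\Delta+2a+2$.

We describe a procedure that accesses $S$ only through membership queries. It maintains a graph $G^\circ$, obtained from $G$ by deleting the vertices found to be in $S$. It also maintains sets $T\subseteq W\subseteq X\subseteq V(G^\circ)$ such that $W\cap S=\emptyset$ and every component of $G^\circ-X$ has at most $2a$ neighbours. Initially $G^\circ=G$, $W=T$ and $X=V(G)$.

Call the groups of $G^\circ-X$ **bundles**. Let $\widetilde G$ be obtained by replacing each bundle by one vertex with the same neighbourhood. A component of $\widetilde G-W$ is either a single bundle or corresponds to one component of $G^\circ-W$.

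Run the first algorithm on every component of $\widetilde G-W$. Stop if it returns a tree for each of them.

Otherwise it returns a set $A$ in some component $\widetilde K$. Replace each bundle vertex of $A$ by its neighbours in $\widetilde K$. This gives a nonempty set $A_1\subseteq X\setminus W$ with $|A_1|\le2a|A|$. Every component of $\widetilde K-A$ disjoint from $A_1$ is a component of $\widetilde K-A_1$. So $\widetilde K-A_1$ has at least $(d-2-2a)|A|\ge\Delta|A_1|$ components.

The Expansion Lemma gives a nonempty $W'\subseteq A_1$ such that each $w\in W'$ *owns* $\Delta$ components of $\widetilde K-W'$ adjacent to it, with no component owned twice. Perform one of the following steps, and repeat.

- **Merge.** If two owned components have the same neighbourhood in $\widetilde G$, of size at most $2a$, remove their vertices from $X$.
- **Query.** Otherwise query every vertex of $W'$. Delete $W'\cap S$ from the graph and add $W^+=W'\setminus S$ to $W$.

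Both steps preserve the invariants. Both shrink $X\setminus W$; for a merge, this is because distinct bundles have distinct neighbourhoods. So the procedure takes polynomial time.

*Claim.* Throughout the procedure, $|W|=O(m)$.

Divide the components of $G^\circ-W$ into *classes*. A component with more than $a$ neighbours forms its own class, and the others are classified by neighbourhood. Let $\Phi$ be the number of classes. At most $k$ components meet $S$, so Lemma 2.1 in $G-S$ gives
$$\Phi\le2a(|W|+1)+k.\tag{2}$$
Merges do not change $\Phi$.

Consider a query step. Represent each of the $\Delta|W^+|$ components owned by $W^+$ by a corresponding component of $G^\circ-W-W'$. Suppose these fall into $x$ classes after the step. Each has a neighbour in $W^+$, so these classes are new. At most one old class disappears. Hence $\Phi$ increases by at least $x-1$.

At most $x$ of these components have more than $a$ neighbours after the step. By Lemma 2.1 in $G-T$, at most $a|W'|$ have more than $a$ neighbours in $W'$. Each remaining component had at most $2a$ neighbours before the step. Since no merge was possible, their old neighbourhoods were pairwise distinct.

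An old neighbourhood is determined by its trace on $W'$ together with the new neighbourhood. Suppose $w\in W^+$ owns $n_w$ remaining components, with $\alpha_w$ distinct traces and $\alpha'_w$ distinct new neighbourhoods. Then
$$n_w\le\min\{\Delta,\alpha_w\alpha'_w\}\le\sqrt\Delta\,(\alpha_w+\alpha'_w).$$
Each of these traces and neighbourhoods contains $w$ and has size at most $a$. By Lemma 2.1 in $G-T$, there are at most $2a|W'|$ traces in total. So $\sum_w\alpha_w\le2a^2|W'|$ and $\sum_w\alpha'_w\le ax$. Altogether,
$$\Delta|W^+|\le x+a|W'|+\sqrt\Delta\,(2a^2|W'|+ax)\le3a^2\sqrt\Delta\,(x+|W'|).$$

It follows that $x\ge(2a+3)|W^+|-|W'|$. Thus $\Phi$ increases by at least $(2a+1)|W^+|-2|W'\cap S|$. Summing over the query steps and using (2) gives
$$|W\setminus T|\le2a(|T|+1)+3k.$$
This proves the claim.

The sequence of query answers, which we call the **transcript**, therefore has $O(m)$ bits. It determines the entire run.

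**Step 2: dividing the trees into parts.** Call a component of the final graph $G^\circ-W$ *big* if it has more than $2a$ neighbours, and *small* otherwise. By (2), there are $O(m)$ big components and $O(m)$ groups of small components.

For each big component $K$, root the tree from Step 1 at a vertex of $X$. For $u\in X\cap K$, let the *cell* of $u$ consist of $u$ and the vertices of its child bundles. Cells are connected in $G^\circ$, and they form a rooted tree in which each cell has at most $d^2$ children. Except at the root, $u$ has a neighbour in its parent cell.

Process the cells bottom-up. Consider the union of the current cell and the descendants reachable from it through unmarked cells. Mark the current cell if this union has more than $a$ neighbours in $W$. The unions that cause marks are disjoint and connected, and at most $k$ of them meet $S$. By Lemma 2.1 in $G-S$, there are $O(m)$ marks in total.

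Also mark the root cells, and close the marks under least common ancestors. Cut the cell trees immediately above the marked cells. This gives $O(m)$ connected **parts**. For a part $U$, let its *leader* $r(U)$ be the vertex of $X$ in its top cell. Then:

- The parts of $K$ form a rooted tree with at most $d^2$ children per part, because the marks are closed under least common ancestors.
- The set $U\setminus\{r(U)\}$ has at most $2ad+ad^2$ neighbours in $W$. Indeed, it consists of at most $d$ bundles and at most $d^2$ sets with at most $a$ such neighbours each.

Order these neighbours and call the result the **list** of $U$.

Take a spanning tree of each part, and join each non-root leader to its parent part by an edge. This gives a forest $F$ with one rooted spanning tree for each big component. Each part is a subtree whose highest vertex is its leader.

Everything constructed so far is determined by the transcript.

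**Step 3: small skeletons.** Let $V_b$ be the union of the big components, and put $J=G^\circ[W\cup V_b]-S$. Apply Lemma 3.2 to $J$ with $Q=\emptyset$, protecting $F-S$. As terminals use $W$ and all leaders outside $S$. Let $J',Y_1$ be the output.

Put $J^+=J'\cup F$ and $Y_0=Y_1\cup(S\cap V_b)$. Then $|Y_0|=O(m)$, and $J^+-Y_0$ has bounded treewidth.

Since $S\cap T=\emptyset$, a connected set in $J^+-Y_0$ with more than $2a$ neighbours in $Y_0$ has more than $a$ in $Y_0\setminus S$ or more than $a$ in $Y_0\setminus T$. By Lemma 2.1 in $G-S$ and in $G-T$, there are only $O(m)$ disjoint such sets. Lemma 2.2 therefore gives $Y\supseteq Y_0$ of size $O(m)$ such that every component of $J^+-Y$ has $O(1)$ neighbours in $J^+$.

These components are also the components of $J'-Y$. In $J'$ they form $O(m)$ groups. Choose one component from each group as its *delegate*.

For each $y\in Y\cap V_b$ that is not a root of $F$, let $\pi(y)$ be its nearest proper $F$-ancestor in $Y$. The $F$-path from $y$ to $\pi(y)$ is an edge or has its interior in one component of $J^+-Y$. In the latter case, choose that component too.

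The **skeleton** of a big component $K$ is obtained from $J^+[K]$ by contracting each chosen component and deleting the unchosen ones. Skeletons are minors of $G-T$, and they have $O(m)$ vertices in total.

**Step 4: the signature.** The signature begins with the transcript. Next, for each group $U$ of small components, in a fixed order, it records the type of $(G^\circ\langle U\rangle-S,N(U))$. Finally it lists the canonically numbered skeletons, in a fixed order of the big components, with the following annotations.

1. For each vertex, record whether it is in $Y\cap S$, is in $Y\setminus S$, is a delegate, or is another contracted component.
2. Record $\pi(y)$ by a directed mark on the first skeleton edge of its path. If this edge enters a contracted component, also record the position of $\pi(y)$ among that component's $O(1)$ neighbours.
3. Record whether $y$ is a leader. If it is a non-root leader, record the position of its part among the children of its parent part.

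These data determine the part containing each $y\in Y\cap V_b$, by induction from the roots. If $y$ is not a leader, it lies in the same part as $\pi(y)$. If it is a non-root leader, it lies in the recorded child of the part of $\pi(y)$.

We can now name neighbours in $W$ with $O(1)$ bits each.

4. For each non-leader $y\in(Y\cap V_b)\setminus S$, record its $J'$-neighbours in $W$ as a subset of its part's list.
5. For each delegate, record its $J'$-neighbours in some order, and the type of $(J'\langle U\rangle,N_{J'}(U))$ for its group $U$ with respect to that order.

In item 5, a neighbour outside $W$ is named by its position among the delegate's skeleton neighbours. For a neighbour $w\in W$, take a vertex $u$ of the delegate adjacent to $w$. Follow $F$ upwards from $u$ to the first vertex $y\in Y$. All leaders are in $Y$, so $u$ is not a leader and $y$ lies in the same part as $u$. Also, $y$ is a skeleton neighbour of the delegate. Name $w$ by the position of $y$ among these neighbours and the position of $w$ in the list of that part.

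The annotations use $O(1)$ bits per vertex and edge. There are $2^{O(m)}$ transcripts and $2^{O(m)}$ sequences of skeleton sizes. By (R1), there are $2^{O(m)}$ signatures, each computable in the stated time.

It remains to check that the signature determines the equivalence class. Edges within $W$, and edges between $W$ and surviving leaders, were never deleted. The annotations determine all other edges of $J'[Y\setminus S]$ and the boundary and type of every group, up to an isomorphism fixing $W$ pointwise. The types of the small groups are recorded too. Replacing groups one at a time shows that equal signatures give $G-S\equiv_WG-S'$. Since $T\subseteq W$, the theorem follows. ∎

## 6. A single-exponential algorithm

**Lemma 6.1.** Let $(G,T,k)$ be a terminal instance with $\operatorname{tw}(G-T)\le w$, and let $D\subseteq V(G)\setminus T$. In time $2^{O(|T|+k+w)}n^{O(1)}$ one can compute a family of $2^{O(|T|+k+w)}$ subsets of $D$ with the following property. For every admissible $S\subseteq D$, the family contains a set $S'$ with $|S'|\le|S|$ and $G-S'\equiv_TG-S$.

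*Proof.* By (R2), compute a rooted binary tree decomposition of $G-T$ of width $O(w)$ with an empty root bag. Let $G_t$ be induced by $T$ and the bags in the subtree at $t$.

We compute tables bottom-up. The candidates at $t$ are the unions of a subset of $D\cap\beta(t)$ and one entry from each child's table. Discard a candidate $S$ if $|S|>k$ or $G_t-S$ has a $K_h$ minor. Otherwise put $R=S\cap\beta(t)$, and compute the signature of $S\setminus R$ in the terminal instance
$$\bigl(G_t-R,\ (T\cup\beta(t))\setminus R,\ k\bigr).$$
Keep a smallest candidate for each pair consisting of $R$ and a signature. Theorem 5.1 gives the size and time bounds.

The invariant is as follows. Let $S\subseteq D\cap V(G_t)$ be admissible in $G_t$. Then the table contains a set $S'$ that is no larger, has the same intersection with $\beta(t)$, and satisfies
$$G_t-S'\equiv_{(T\cup\beta(t))\setminus S}G_t-S.$$
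To prove it, replace the restrictions of $S$ to the children by table entries, one at a time. Each child graph attaches to the rest only through its bag and $T$. So equivalence, and with it $K_h$-minor-freeness, is preserved. The resulting candidate is kept or replaced by an equivalent one that is no larger. The root table is the required family. ∎

In the **annotated problem** $(G,D,k)$, a solution of $\mathcal F$-Deletion must be contained in $D$.

**Lemma 6.2.** The annotated problem can be solved in time $2^{O(k)}n^{O(1)}$.

*Proof.* First suppose we know a set $X$ with $|X|\le k+1$ such that $G-X$ has no minor in $\mathcal F$. Guess the intersection $R\subseteq X\cap D$ of a solution with $X$. Apply Theorem 4.1 to $(G-R,X\setminus R,k-|R|)$.

For each triple, $G'$ has treewidth $O(k)$. Apply Lemma 6.1 to $G'$ with deletable set $D\setminus(X\cup Z)$. Test each resulting set, together with $R$, in $G$.

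Suppose a solution with this $R$ exists. Its remaining vertices avoid $Z$ for some triple, and so does their replacement from Lemma 6.1. Property 1 of Theorem 4.1, applied to both sets, shows that the replacement together with $R$ is a solution.

To obtain $X$, use iterative compression [C+]. Insert the vertices one at a time, and apply the procedure above with every vertex deletable. Reject if it ever fails. ∎

**Lemma 6.3.** Fix $\gamma>0$. Let $P$ be a $K_h$-minor-free graph on $x$ vertices, and let $T,D\subseteq V(P)$ be disjoint. In time $2^{O(k)}x^{O(1)}$ one can compute $D^*\subseteq D$ and a graph $P^*$ such that:

1. $|V(P^*)|\le2^{O(k)}x^\gamma(|T|+1)$ and $P^*\equiv_{T\cup D^*}P$;
2. for every $S\subseteq D$ with $|S|\le k$, there is $S'\subseteq D^*$ with $|S'|\le|S|$ and $P-S'\equiv_TP-S$.

*Proof.* Apply Theorem 4.1 to $(P,T,k)$. For each triple $(Z,P',Y)$, use (R2) and Lemma 2.2 to enlarge $Y$ to a set $Y'$ of size $O((k+1)|T|)$ such that every group of $P'-Y'$ has $O(k)$ neighbours. There are $O(|Y'|+1)$ groups, each of treewidth $O(k)$.

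For each group $U$, apply Lemma 6.1 to $P'\langle U\rangle$, with terminals $N_{P'}(U)$ and deletable set $(D\cap U)\setminus Z$. Let $D^*$ be the union, over all triples, of $D\cap Y'$ and all members of these families. Then $|D^*|\le2^{O(k)}x^\gamma(|T|+1)$.

Every set $S$ in property 2 is admissible, so it avoids $Z$ for some triple. Keep $S\cap Y'$ and replace each $S\cap U$ by its representative. The resulting set $S'\subseteq D^*$ is no larger and also avoids $Z$. Hence
$$P-S\ \equiv_T\ P'-S\ \equiv_T\ P'-S'\ \equiv_T\ P-S'.$$
Finally, obtain $P^*$ from Corollary 3.3 with terminal set $T\cup D^*$. ∎

## 7. Linear time

Every minor of a yes-instance is $K_{q+k}$-minor-free and has at most $d$ edges per vertex, where now $d=O(k)$. We reject after reading more than $dn$ edges.

**Lemma 7.1.** There is an absolute constant $c_0$ with the following property. Given $(G,k)$ and $0<\delta\le1/(k+2)$, in time $O(\delta^{-c_0}n)$ one can either correctly reject or find a set $W$ with $|W|\le\delta n$ such that every component $U$ of $G-W$ has $|N[U]|=O(\delta^{-c_0})$.

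*Proof.* We follow the contraction-and-splitting method of [LR], and reject whenever a bound valid for yes-instances fails.

Put the vertices of degree greater than $\Delta=4d/\delta$ into $W$ and remove them. There are at most $\delta n/2$ of these.

The separator algorithm of [AST] finds, in polynomial time, a $K_{q+k}$ minor or a balanced separator of size $(q+k)^{3/2}\sqrt x$ in an $x$-vertex graph. Applied recursively, it splits any $x$-vertex subgraph of the remaining graph into connected sets of size at most $\rho_0$ by cutting
$$O\bigl(\Delta(q+k)^{3/2}x/\sqrt{\rho_0}\bigr)$$
edges. Choose $\rho_0$, polynomial in $1/\delta$, so that this is at most $\delta x/(32d)$.

Maintain a partition into connected clusters of size at most $\rho_0$, starting with singletons. Let $w$ be the number of edges between clusters. Weight each edge of the quotient graph by the number of edges it represents.

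In one round, each cluster selects its heaviest incident quotient edge, with consistent tie-breaking. The selected edges form a forest. The quotient is $2d$-degenerate, so this forest has weight at least $w/(4d)$. It contains a star forest of weight at least $w/(8d)$. Merge these stars and split each resulting cluster as above. The new number of edges between clusters is at most
$$\Bigl(1-\frac1{8d}\Bigr)w+\frac{\delta n}{32d}.$$

After $O(d\log(d/\delta))$ rounds we have $w\le\delta n/2$. Put one end of each edge between clusters into $W$. Now every component $U$ of $G-W$ has $|N[U]|\le(\Delta+1)\rho_0$.

A merged star has at most $\rho_0+\Delta\rho_0^2$ vertices. So each round takes time $n$ times a polynomial in $1/\delta$. All the exponents are absolute constants. ∎

### Proof of Theorem 1

We solve the annotated problem $(G,D,k)$, starting with $D=V(G)$. Fix $\gamma=1/(2c_0)$. Below we choose $1/\delta=2^{O(k)}$ and then $n_0=2^{O(k)}$.

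If $n\le n_0$, use Lemma 6.2. Otherwise we will, in time $2^{O(k)}n$, either reject, branch into at most $q$ instances with parameter $k-1$, or halve the number of vertices.

**Pieces.** Apply Lemma 7.1. Let $\rho=O(\delta^{-c_0})$, with $\rho\ge1/\delta$, bound the sizes $|N[U]|$. Radix-sort the components of $G-W$ by neighbourhood. Pack components with the same neighbourhood into **pieces** of size at most $2\rho$, so that each neighbourhood has at most one piece smaller than $\rho$.

If a solution $S$ exists, then
$$\sum_{U\text{ a piece}}(|N(U)|+1)\le2^{O(k)}(\delta n+\rho).\tag{3}$$
To see this, first note that the pieces meeting $S$ contribute at most $k(\rho+1)$. From each other piece choose one component, and apply Lemma 2.1 in $G-S$. The pieces with more than $a$ neighbours in $W\setminus S$ contribute $O((k+1)|W|)$ in total. Each remaining piece contributes at most $a+k+1$, and there are at most $n/\rho+2^ka(|W|+1)$ of them.

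**Branching.** Call $v\in W$ *heavy* if the pieces adjacent to it have total size at least $n/(8(k+1))$. There are at most $8(k+1)\rho$ heavy vertices.

For each piece with at least $q$ heavy neighbours, record the first $q$ of them. Suppose some set $A$ is recorded at least $q+k$ times. Deleting at most $k$ vertices outside $A$ leaves a $K_{q,q}$ minor, and hence a $K_q$ minor. So every solution meets $A$. Branch to $(G-v,D\setminus\{v\},k-1)$ for each $v\in A\cap D$, rejecting if $k=0$.

Otherwise at most $(q+k)(8(k+1)\rho)^q$ pieces have $q$ or more heavy neighbours.

**Shrinking.** For every piece $U$ such that $G\langle U\rangle$ is $K_h$-minor-free, apply Lemma 6.3 with terminals $N(U)$ and deletable set $D\cap U$. Replace $G\langle U\rangle$ by $P^*$ and $D\cap U$ by $D^*$.

By Lemma 6.3, each replacement preserves the existence of a solution, and every solution of the new instance solves the old one. Each piece has $|N[U]|\le3\rho=2^{O(k)}$, so all tests and replacements together take time $2^{O(k)}n$.

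Suppose a solution $S$ exists. If $U$ was not replaced, then $G\langle U\rangle$ has a $K_{2q}$ minor, so $|S\cap N[U]|>q$. Therefore $U$ meets $S$, is adjacent to a non-heavy vertex of $S$, or has at least $q$ heavy neighbours. The total size of such pieces is at most
$$2k\rho+\frac n8+2\rho(q+k)(8(k+1)\rho)^q.$$

Since $(3\rho)^\gamma=O(\delta^{-1/2})$, inequality (3) and Lemma 6.3 bound the order of the new graph by
$$2^{c_1(k+1)}\delta^{1/2}n+\frac n8+2^{O(k)}\delta^{-O(1)},$$
where $c_1\ge1$ is an integer independent of $\delta$.

Set $\delta=2^{-2c_1(k+1)-6}$. The first term is then $n/8$, and the last is $2^{O(k)}$. Choose $n_0=2^{O(k)}$ so that the last term is at most $n_0/4$. A yes-instance now shrinks to at most $n/2$ vertices. Reject if the new graph is larger, and otherwise recurse on it.

**Running time.** For a sufficiently large constant $b\ge2q$, the running time satisfies
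$$\tau(n,k)\le b^{k+1}n+\max\{\tau(n/2,k),\ q\,\tau(n,k-1)\},$$
and the base cases take time at most $b^{k+1}n$. Induction gives $\tau(n,k)\le2b^{k+1}n$. ∎

Corollary 2 is the case $k=0$.

## References

- **[AST]** N. Alon, P. Seymour, R. Thomas. A separator theorem for graphs with an excluded minor and its applications. STOC 1990.
- **[B]** B. S. Baker. Approximation algorithms for NP-complete problems on planar graphs. *J. ACM*, 1994.
- **[BBK]** D. Blandford, G. Blelloch, I. Kash. Compact representations of separable graphs. SODA 2003.
- **[BL]** L. Babai, E. Luks. Canonical labeling of graphs. STOC 1983.
- **[BST]** J. Baste, I. Sau, D. M. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. *SIAM J. Comput.*, 2023. arXiv:1907.04442.
- **[C+]** M. Cygan et al. *Parameterized Algorithms*. Springer, 2015.
- **[DH]** E. Demaine, M. Hajiaghayi. Linearity of grid minors in treewidth with applications through bidimensionality. *Combinatorica*, 2008.
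- **[DHK]** E. Demaine, M. Hajiaghayi, K. Kawarabayashi. Algorithmic graph minor theory: decomposition, approximation, and coloring. FOCS 2005.
- **[EKK]** K. Eickmeyer, K. Kawarabayashi, S. Kreutzer. Model checking for successor-invariant first-order logic on minor-closed graph classes. LICS 2013.
- **[FLMS]** F. Fomin, D. Lokshtanov, N. Misra, S. Saurabh. Planar $\mathcal F$-deletion: approximation, kernelization and optimal FPT algorithms. FOCS 2012.
- **[FR]** M. Fürer, B. Raghavachari. Approximating the minimum-degree Steiner tree to within one of optimal. *J. Algorithms*, 1994.
- **[G]** M. Grohe. Local tree-width, excluded minors, and approximation algorithms. *Combinatorica*, 2003. Proposition 3.9 in arXiv:math/0001128.
- **[GKR]** M. Grohe, K. Kawarabayashi, B. Reed. A simple algorithm for the graph minor decomposition. SODA 2013.
- **[GSW]** M. Gorsky, M. Seweryn, S. Wiederrecht. The price of homogeneity is polynomial. arXiv:2602.01882, 2026.
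- **[JLS]** B. Jansen, D. Lokshtanov, S. Saurabh. A near-optimal planarization algorithm. SODA 2014.
- **[K+]** E. J. Kim, A. Langer, C. Paul, F. Reidl, P. Rossmanith, I. Sau, S. Sikdar. Linear kernels and single-exponential algorithms via protrusion decompositions. *ACM Trans. Algorithms*, 2016.
- **[KP]** T. Kociumaka, M. Pilipczuk. Deleting vertices to graphs of bounded genus. *Algorithmica*, 2019.
- **[KPS]** T. Korhonen, M. Pilipczuk, G. Stamoulis. Minor containment and disjoint paths in almost-linear time. FOCS 2024. arXiv:2404.03958.
- **[KTW]** K. Kawarabayashi, R. Thomas, P. Wollan. A new proof of the flat wall theorem. *J. Combin. Theory B*, 2018.
- **[LLSZ]** N. Linial, M. Luby, M. Saks, D. Zuckerman. Efficient construction of a small hitting set for combinatorial rectangles in high dimension. *Combinatorica*, 1997.
- **[LR]** R. Levi, D. Ron. A quasi-polynomial time partition oracle for graphs with an excluded minor. *ACM Trans. Algorithms*, 2015.
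- **[MSST]** L. Morelle, I. Sau, G. Stamoulis, D. M. Thilikos. Faster parameterized algorithms for modification problems to minor-closed classes. *TheoretiCS*, 2024. arXiv:2210.02167.
- **[RS95]** N. Robertson, P. Seymour. Graph Minors XIII. The disjoint paths problem. *J. Combin. Theory B*, 1995.
- **[RS03]** N. Robertson, P. Seymour. Graph Minors XVI. Excluding a non-planar graph. *J. Combin. Theory B*, 2003.
- **[SST]** I. Sau, G. Stamoulis, D. M. Thilikos. A more accurate view of the Flat Wall Theorem. *J. Graph Theory*, 2024. arXiv:2102.06463.
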